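\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\plog}{\mathrm{polylog}}

\title{\textsc{The conformal structure of random triangulations with a boundary}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the scaling limit of the Riemann uniformization of uniform random triangulations with a boundary. For the uniform infinite half-planar triangulation, the counting measures on boundary and inner vertices converge to the length and area measures of the $\sqrt{8/3}$-quantum wedge. For Boltzmann triangulations of a polygon they converge to those of the quantum disk.

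Curien had shown, under an unproved assumption, that subsequential limits of the boundary measure are non-atomic, fully supported and of dimension $\frac13$. Our result needs neither the assumption nor the subsequence, and it identifies the limit. The proof explores the map by an SLE$_6$ that is restarted at suitable times, and ends with a rigidity theorem for homeomorphisms between space-filling SLE$_6$ curves.
\end{abstract}

\section*{Introduction}

Glue equilateral triangles at random into a half-plane and flatten the result by a conformal map. Where do the vertices go? The prediction, in the form given by Duplantier and Sheffield \cite{DS11}, is that they are distributed according to the exponential of a Gaussian free field with parameter $\varrho=\sqrt{8/3}$. We prove this for uniform triangulations with a boundary.

\paragraph{Random planar triangulations.}
Our triangulations have a simple boundary and no loops, but may have multiple edges. The \emph{Boltzmann triangulation} $M_p$ of the $p$-gon gives weight $(2/27)^n$ to each triangulation with $n$ inner vertices. Its local limit as $p\to\infty$ is Angel's uniform infinite half-planar triangulation (UIHPT) $T_{\infty,\infty}$, see \cite{Ang05,AC15}. Declaring every face to be an equilateral triangle turns these maps into bordered Riemann surfaces.

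\paragraph{Liouville quantum gravity.}
A Gaussian free field $h$ with free boundary conditions defines an area measure $\m_h=e^{\varrho h}d^2z$ and a boundary length measure $\nu_h=e^{\varrho h/2}dx$. The variants of $h$ that should correspond to $M_p$ and to $T_{\infty,\infty}$ are the \emph{quantum disk} and the \emph{$\varrho$-quantum wedge} of \cite{She16,DMS21}. Throughout, $\varrho=\sqrt{8/3}$, and we multiply $\m_h$ by the deterministic constant for which the quantum disk of unit boundary length has mean area $2/3$.

\subsection*{Conformal structure of the UIHPT}

Let $f$ be the uniformization of $T_{\infty,\infty}$ onto the upper half-plane $\HH$ that sends the root edge to $[-\frac12,\frac12]$ and infinity to infinity. Write $\X_k$, $k\in\mathbb Z$, for the images of the boundary vertices, with $\X_0=-\frac12$. Curien \cite{Cur15} studied the random measures
\[
\mu_n=\frac1n\sum_{k=1}^n\delta_{\X_k/\X_n}.
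\]
Under an assumption $(*)$ on the exploration of the map by an SLE$_6$, he proved that every subsequential limit of $\mu_n$ is non-atomic, has support $[0,1]$ and has dimension $1/3$. He asked whether $\mu_n$ converges to a Liouville boundary measure.

\begin{theorem}\label{thm:half}
Let $(\HH,h,0,\infty)$ be a $\sqrt{8/3}$-quantum wedge, dilated so that $\nu_h[0,1]=1$. Then
\[
\Big(\frac1n\sum_{k\in\mathbb Z}\delta_{\X_k/\X_n},\ \frac1{n^2}\sum_{v\ \mathrm{inner}}\delta_{f(v)/\X_n}\Big)\ \xrightarrow[n\to\infty]{(d)}\ (\nu_h,\m_h)
\]
for the vague topology on $\overline\HH$. In particular $\mu_n$ converges in distribution to the restriction of $\nu_h$ to $[0,1]$, which is almost surely non-atomic, of full support and of dimension $1/3$.
\end{theorem}

We deduce this from a finite-volume statement. Let $v_0,\dots,v_{p-1}$ be the boundary vertices of $M_p$ in counterclockwise order. Let $f_p:M_p\to\overline\D$ be the uniformization sending $v_0,v_{\lfloor p/3\rfloor},v_{\lfloor 2p/3\rfloor}$ to $1,e^{2i\pi/3},e^{4i\pi/3}$.

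\begin{theorem}\label{thm:disk}
Let $(\D,h,1)$ be a marked quantum disk of unit boundary length, embedded so that the cube roots of unity cut the circle into arcs of equal $\nu_h$-length. Then
\[
\Big(\frac1p\sum_{k=0}^{p-1}\delta_{f_p(v_k)},\ \frac1{p^2}\sum_{v\ \mathrm{inner}}\delta_{f_p(v)}\Big)\ \xrightarrow[p\to\infty]{(d)}\ (\nu_h,\m_h)
\]
for the weak topology on $\overline\D$. The largest diameter of a face of $f_p(M_p)$ tends to $0$ in probability.
\end{theorem}

\begin{remark}
The limit in Theorem \ref{thm:half} differs slightly from the candidate written in \cite[Question 1]{Cur15}. The field has free boundary conditions, and the mass of $[0,1]$ is normalized by a dilation rather than by a division. The points $0$ and $1$ then play the same role, as they do for $\mu_n$.
\end{remark}

\paragraph{Earlier work.}
Several embedded random maps are now known to converge to Liouville quantum gravity. Gwynne, Miller and Sheffield \cite{GMS21} treated mated-CRT maps under the Tutte embedding. Holden and Sun \cite{HS23} treated the maps $M_p$ themselves under the Cardy embedding, which is defined from percolation crossing probabilities rather than from the Riemann surface. Holden \cite{Hol26} and Holden and Yu \cite{HY26} treated tree-weighted maps, for which $\varrho=\sqrt2$, under the Tutte, circle packing and Riemann embeddings.

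Two recent preprints are closest to our results. OpenAI \cite{OAI26} treats FK-weighted maps of the sphere, uniformized through their flag triangles; the case $q=1$ is that of uniform general maps. Huang, Wang, Wu and Meng \cite{HWWM26} treat circle packings of uniform simple triangulations of the sphere. These two theorems concern other surfaces, without boundary, and do not give the behavior of $\mu_n$. On the other hand, like \cite{HS23}, they include graph distances, which we do not consider. We use none of these convergence results, and no mating-of-trees bijection.

\subsection*{Strategy}

We start from the observation of \cite{Cur15} that, by locality, an SLE$_6$ running on the Riemann surface discovers the map by a peeling process. The boundary lengths on the two sides of the tip then evolve as an explicit random walk plus an error, which comes from the displacement of the curve between peeling steps. Assumption $(*)$ says that this error is negligible.

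We do not prove $(*)$. Instead we \emph{restart} the SLE$_6$ in the unexplored triangulation each time the lengths have moved by $\eps p$. The errors of the different stages are then independent and symmetric. There are about $\eps^{-3/2}$ stages, so the total error is of order $\eps^{1/4}p$.

The price is that we must show that restarts are conformally negligible, and for this the faces must be small. We prove that first, with explorations along Brownian motion. Self-duality and the spatial Markov property give a polylogarithmic bound on extremal distances. This forces boundary edges to be polynomially small, which in turn removes the logarithms.

Iterating the exploration inside the pieces that it cuts off, we obtain in the limit a branching SLE$_6$ whose boundary lengths have the same law as on a quantum disk. Matching the two pictures gives a homeomorphism of the disk that sends one space-filling SLE$_6$ to another. Theorem \ref{thm:rigid} shows that it is conformal.

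The comparison of two pictures with the same boundary lengths is in the spirit of \cite{GM21}, and the iteration of SLE$_6$ in bubbles goes back to \cite{CN06}. Theorem \ref{thm:rigid} is related to the welding uniqueness theorem of \cite{MMQ21}, where the homeomorphism is assumed to be conformal off the curve. Its proof first establishes regularity and then uses isotropy, a scheme also found in \cite{IM19,OAI26}. Sums of squared diameters were bounded through the same estimate of \cite{GHM20} in \cite{DM25}.

\medskip
Section \ref{sec:back} collects background. Section \ref{sec:BM} contains the a priori estimates, Section \ref{sec:restart} the restarted exploration, and Section \ref{sec:rigid} the rigidity theorem. Theorems \ref{thm:half} and \ref{thm:disk} are proved in Section \ref{sec:proof}, and Section \ref{sec:comments} lists what remains open.

\tableofcontents

\section{Background on triangulations and quantum disks}\label{sec:back}

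We write \emph{whp} for ``with probability tending to $1$ as $p\to\infty$''. The symbol $\plog$ denotes a quantity $(\log p)^C$ with $C$ universal. Constants may change from line to line.

\subsection{Peeling}

We refer to \cite{Ang03,AC15,CLG17} for the following facts. The law of $M_p$ is invariant under reflection and under re-rooting along the boundary. Its partition function is
\[
Z_p=\frac{(2p-4)!}{(p-2)!\,p!}\Big(\frac94\Big)^{p-1},\qquad z_p:=9^{-p}Z_p\sim c\,p^{-5/2}.
\]
The number $|M_p|$ of inner vertices has mean $(p-1)(2p-3)/3$, and $|M_p|/p^2$ converges in law to a variable of mean $2/3$. Cutting along an edge shows that the mean number of edges joining two given vertices at boundary distance $k$ is
\begin{equation}\label{eq:chord}
Z_{k+1}Z_{p-k+1}/Z_p=81\,z_{k+1}z_{p-k+1}/z_p .
\end{equation}

To \emph{peel} a boundary edge is to reveal the face incident to it. The third vertex is new with probability $\frac23z_{p+1}/z_p$. It lies $k$ edges to the right with probability $q_{-k}z_{p-k}/z_p$, where $q_{-k}=9^{-k}Z_{k+1}$, and likewise on the left. In these cases the face splits the map in two pieces.

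Our explorations have a \emph{target}, which is a boundary vertex or arc. The unrevealed piece containing it is \emph{the hole}, and the other piece is \emph{cut off}. A boundary arc is \emph{reached} when a peeled face has a vertex in it. An exploration is \emph{Markovian} if each peeled edge is chosen from what has been revealed and from independent randomness. At a stopping time of such an exploration, the unrevealed pieces are independent Boltzmann triangulations given their perimeters. Comparing mean volumes, the perimeter $P$ of any one of them satisfies
\begin{equation}\label{eq:perim}
E[P^2]\le Cp^2 .
\end{equation}

On the UIHPT the peeling steps are i.i.d., with probabilities $\frac23$ and $q_{-k}$. We write $P_\infty$ for the law of an exploration run on the UIHPT. The change of perimeter is then a centered random walk with steps at most $1$, in the domain of attraction of the spectrally negative $\frac32$-stable law. Up to a stopping time at which the target has been neither reached nor cut off, and at which the hole has perimeter $P$,
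\begin{equation}\label{eq:RN}
\text{the exploration of $M_p$ has density $z_P/z_p$ with respect to $P_\infty$.}
\end{equation}

\paragraph{Exploring along a path.}
Start a reflected Brownian motion, or a chordal SLE$_6$ aimed at the target, from the midpoint of a boundary edge. Peel this edge. Then peel each edge on which the path hits the hole, revealing the pieces that are cut off. Both paths avoid the vertices, and up to a time change their law until they hit the hole depends only on the revealed part. The exploration is therefore Markovian, even when the past of the path counts as revealed \cite[Section 2.4]{Cur15}.

\subsection{The shape of the faces}

\begin{lemma}\label{lem:deg}
Whp no vertex of $M_p$ is incident to more than $\log^2p$ faces.
\end{lemma}

\begin{proof}
Let $v$ be a boundary vertex of a Boltzmann triangulation, and keep peeling an edge incident to $v$. Then $v$ stays on a single unrevealed piece. If this piece has perimeter $P\ge3$, it has exactly one face at $v$ with probability $Z_{P-1}/Z_P\ge c$. If $P=2$, it is empty with probability $8/9$. So the number of faces at $v$ has a uniform exponential tail. When $M_p$ is peeled completely, every inner vertex is such a boundary vertex at the moment it is discovered. The mean number of bad vertices is thus at most $Cp^2e^{-c\log^2p}$.
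\end{proof}

\begin{lemma}\label{lem:fat}
Let $M$ be a triangulation of a polygon with at most $\Delta\ge2$ faces at each vertex. Let $g$ map $M$ conformally onto a rectangle or an equilateral triangle whose corners are images of vertices. If $t$ is a face and $e$ is an edge sharing a vertex with $t$, then
\[
\diam g(t)\le\Delta^C\diam g(e)\qquad\text{and}\qquad(\diam g(t))^2\le\Delta^C\,\mathrm{Area}\,g(t).
\]
\end{lemma}

\begin{proof}
The open flat ball of radius $\sqrt3/2$ around a vertex $v$ is a cone. A power map with exponent in $[1/\Delta,3]$ sends it onto $\D$ if $v$ is inner. If $v$ is on the boundary, such a map sends it onto a sector whose angle $\pi$, $\pi/2$ or $\pi/3$ is that of the polygon at $g(v)$. The polygon is convex, so in this chart $g$ extends by reflections to a univalent function $g_v$ on $\D$.

The flat ball of radius $3/4$ is sent into $\{|z|\le1-c/\Delta\}$. By Koebe's distortion theorem, $g_v/|g_v'(0)|$ is $\Delta^C$-bi-Lipschitz there. Each face at $v$ occupies an area at least $c/\Delta$ of this region, and each edge at $v$ a length at least $c$. The three balls of radius $3/4$ cover $t$. Comparing derivatives at the center of $t$ shows that the three numbers $|g_v'(0)|$ agree up to a factor $\Delta^C$. Both bounds follow.
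\end{proof}

We will apply this to $M_p$ and to its holes, with $\Delta^C=\plog$.

\subsection{SLE$_6$ on the quantum disk}\label{sec:SLEback}

Let $\gamma$ be a chordal SLE$_6$ in $\HH$, with driving function $W$ and Loewner maps $g_t:H_t\to\HH$. It is a continuous transient curve. Almost surely it misses any given point other than its endpoints, contains no real interval, has no triple point and visits no real point twice. The components of $\HH\setminus\gamma$, called \emph{bubbles}, are Jordan domains. See \cite{RS05,Law05,MW17}.

A \emph{trajectory} is a maximal real solution of $\dot x=2/(x-W)$. It lives on an interval $[0,t_2)$ or $(t_1,t_2)$. The point $g_t^{-1}(x(t))$ does not depend on $t$; it equals $x(0)$ in the first case and $\gamma(t_1)$ in the second. We call it the \emph{point} of the trajectory. A bubble is closed at time $t$ exactly when an interval of trajectories dies at time $t$. Their points form its boundary, and we call $\gamma(t)$ its \emph{closing point}.

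\begin{definition}\label{def:carry}
Let $(L,R)$ be a pair of positive c\`adl\`ag functions on $[0,\zeta)$ without upward jumps. We say that $\gamma$ \emph{carries} $(L,R)$ if there are an increasing homeomorphism $\sigma:[0,\zeta)\to[0,\infty)$ and, for rational $q\in[0,\zeta)$, decreasing homeomorphisms $X_q:(0,R_q)\to(W_{\sigma(q)},\infty)$ such that, for $q<q'$,
\begin{itemize}
\item[(a)] if $\ell<\inf_{[q,q']}R$, the trajectory through $X_q(\ell)$ at time $\sigma(q)$ is at $X_{q'}(\ell)$ at time $\sigma(q')$;
\item[(b)] if $\ell\ge\inf_{[q,q']}R$, this trajectory is dead at time $\sigma(q')$;
\end{itemize}
and if the same holds on the left with $L$. We call $\ell$ the \emph{label} of the trajectory.
\end{definition}

Bubbles then correspond to jumps of $L$ and $R$. The labels parametrize the boundary of a bubble by an interval whose length is the size of the jump.

Run an independent SLE$_6$ between the marked points of a quantum disk with left and right boundary lengths $x$ and $1-x$. Let $(L_t,R_t)_{t<\zeta}$ be the left and right boundary lengths of the unexplored region, in quantum natural time. The curve carries this process, the label being the quantum length to the target. We use the following result of Gwynne and Miller \cite[Theorems 1.1 and 1.2]{GM18}.

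\begin{itemize}
\item[(Q)] Almost surely $\zeta<\infty$ and $(L,R)\to(0,0)$ at $\zeta$. On $\{t<\zeta\}$, the law of $(L,R)|_{[0,t]}$ has density $(L_t+R_t)^{-5/2}\mathbf 1\{\inf_{[0,t]}L\wedge R>0\}$ with respect to two independent spectrally negative $\frac32$-stable processes started from $(x,1-x)$. Given $(L,R)$, the bubbles, marked at their closing points, are independent marked quantum disks whose boundary lengths are the jump sizes.
\end{itemize}

The marked point of a quantum disk is uniform for the boundary length. The area of the disk has finite moments of all orders less than $3/2$ \cite{AG21}.

\section{Brownian motion on a Boltzmann triangulation}\label{sec:BM}

Let $\psi_p:\R/\mathbb Z\to\partial\D$ be the homeomorphism that interpolates $k/p\mapsto f_p(v_k)$. This section proves the following a priori estimate.

\begin{proposition}\label{prop:tight}
The laws of $\psi_p$ are tight for uniform convergence, and every subsequential limit is a homeomorphism. The largest diameter of a face of $f_p(M_p)$ tends to $0$ in probability.
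\end{proposition}

A \emph{quad} $(M;I,J)$ is a triangulation with two disjoint boundary arcs, and the two other arcs are its \emph{sides}. In $M_p$ we speak of a \emph{$\delta$-quad} when the four arcs are deterministic and each has at least $\delta p$ edges. Our estimates are uniform over $\delta$-quads. The \emph{rectangle} of a quad is its uniformization onto $[0,1]\times[0,\lambda]$ with $I$ at the bottom and $J$ at the top. Thus $\lambda=\lambda(M;I,J)$ is the extremal distance between $I$ and $J$, and $1/\lambda$ is the extremal distance between the sides.

We also use the mass $\Ex_M(I,J)=\int_I\partial_n\omega_J$ of Brownian excursions between two disjoint sets of boundary edges, where $\omega_J$ is the harmonic measure of $J$. It is symmetric, additive and conformally invariant. In $\D$ it equals $\frac1\pi\int_I\int_J|x-y|^{-2}$.

\subsection{Crossing a quad in rounds}

\begin{lemma}\label{lem:dual}
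Suppose that the sides of a deterministic quad in $M_p$ have at most $m$ edges each, and that $I$ and $J$ have at least $m$ edges each. Then $P(\lambda\le1)\ge1/2$.
\end{lemma}

\begin{proof}
A rotation by $m$ edges takes one side into $I$ and the other into $J$. So $\lambda$ is at most the extremal distance between the rotated sides, which has the law of $1/\lambda$. Hence $P(\lambda\le1)\ge P(\lambda\ge1)$.
\end{proof}

Fix a $\delta$-quad $(M_p;I,J^0)$. We explore it from $I$ with target $J^0$, and stop when $J^0$ is reached. The boundary of the hole consists of $J^0$, of what remains of the two sides, and of a fourth arc that we call the \emph{source}.

The exploration proceeds in \emph{rounds}. Round $j\ge0$ starts with a hole $M^{(j)}$ and a source $I_j$. It follows a new reflected Brownian motion in $M^{(j)}$, started from the midpoint of the first edge of $I_j$. It ends as soon as the current source is disjoint from $I_j$ and is at extremal distance more than $1$ from $I_j$ \emph{within the region revealed during this round}. This is a stopping time.

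\begin{lemma}\label{lem:rounds}
For all $\delta,\eps>0$ there are $\delta'>0$ and $N$ such that, for large $p$, with probability at least $1-\eps$ the source always has at least $\delta'p$ edges and there are at most $N$ rounds.
\end{lemma}

\begin{proof}
Let $U$ be the union of the left side and the adjacent third of $J^0$, and define $V$ similarly on the right. By \eqref{eq:chord}, the number of edges of $M_p$ joining $U$ to $V$ has mean at most $C_\delta p^{-1/2}$. Put $m=\lceil\delta'p\rceil$ with $\delta'<\delta/4$. When the source first has fewer than $m$ edges, consider the $m$ boundary vertices of the hole nearest to it on each side. They form $m^2$ pairs in $U\times V$ at boundary distance at most $3m$. So the conditional mean of that number of edges is at least $cm^{-1/2}$. The source therefore gets this short with probability at most $C_\delta\sqrt{\delta'}$.

Now suppose that $I_j$ has at least $m$ edges. Extend $J^0$ along the sides to the smallest arc $J'$ that leaves at most $m$ edges on each side. By Lemma \ref{lem:dual}, with conditional probability at least $1/2$ we have $\lambda(M^{(j)};I_j,J')\le1$. On this event the round cannot end before $J'$ is reached, because until then every curve from $I_j$ to $J'$ crosses the revealed region. So the round is the last one, or it shortens a side by at least $m$ edges. The latter happens at most $1/\delta'$ times.
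\end{proof}

Let $J\supset J^0$ be a fixed arc, disjoint from $I$ and not reached before round $j$. Put $\lambda_j=\lambda(M^{(j)};I_j,J)$ and measure heights in the rectangle of this quad.

\begin{lemma}\label{lem:height}
For every $\eps>0$ there is $\Lambda$ such that, given $M^{(j)}$ with $\lambda_j>\Lambda$, the following has probability at least $1-\eps$: the Brownian motion of round $j$ stays below height $\Lambda$ until the round ends or $J$ is reached.
\end{lemma}

\begin{proof}
For large $\Lambda$, with probability at least $1-\eps$, the motion crosses the rectangle from side to side above height $2$ before it gets to height $\Lambda$. If $J$ has not been reached by then, the hole lies above this crossing. The revealed region thus contains $[0,1]\times[0,2]$, and the round is over.
\end{proof}

\begin{corollary}\label{cor:plog}
For a $\delta$-quad, whp $1/\plog\le\lambda\le\plog$.
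\end{corollary}

\begin{proof}
Take $J=J^0$. In a rectangle of width $1$ the area of a face is at most its diameter. By Lemma \ref{lem:fat} all faces therefore have diameter at most some $d=\plog$. Work on the events of Lemmas \ref{lem:rounds} and \ref{lem:height}. If $\lambda_j>\Lambda+d$, then round $j$ does not reach $J$, and the next hole contains the part of the rectangle above height $\Lambda+d$. Hence $\lambda_{j+1}\ge\lambda_j-\Lambda-d$, and so $\lambda_0\le N(\Lambda+d)$. For the lower bound, apply the upper bound to the two sides.
\end{proof}

\subsection{Boundary edges are small}

For a boundary edge $e$ of $M_p$, let $J_e^\delta$ be the set of boundary edges at boundary distance at least $\delta p$ from $e$.

\begin{proposition}\label{prop:edges}
For every $\delta\in(0,\frac12)$, whp every boundary edge $e$ satisfies $\Ex_{M_p}(e,J^\delta_e)\le p^{-1/11}$.
\end{proposition}

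\begin{proof}
Put $k=\lfloor\delta p/20\rfloor$. In $M_P$, fix a window of $k$ consecutive boundary edges, and call \emph{far} the edges at distance at least $4k$ from it. Let $\pi_P$ be the probability that $\Ex(e,\text{far edges})>p^{-1/11}$ for some $e$ in the window. Covering the boundary by $O(1/\delta)$ windows, it suffices to show that $\pi_p\to0$.

\textsc{Step 1: $\pi_P\to0$ for some $P=P(p)$ with $|P-p|\le p^{0.9}$.}
Take a quad $(M_p;I,J)$ in which $I$ has $4k$ edges and each side has $k$ edges. Make $n=\lfloor p^{5/4}\rfloor$ peeling steps, each at a uniform edge among the $k$ central edges of the current source. Stop early if a third vertex lies on the boundary outside the source, or if the perimeter leaves $[p-p^{0.9},p+p^{0.9}]$. Since $n^{2/3}\ll p^{0.9}$, \eqref{eq:RN} shows that whp we do not stop early.

Let $\lambda_j$ be the extremal distance from the source to $J$ after $j$ steps. Let $\alpha_j$ be the sum, over the $k$ central edges, of the area of the incident face in the current rectangle. Both are set to $0$ after an early stop. Recall that $\lambda_j$ is the least Dirichlet energy of a function equal to $0$ on one side and to $1$ on the other. Restricting the horizontal coordinate to the next hole, we see that $\lambda_j-\lambda_{j+1}$ is at least the area of the peeled face. Therefore
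\[
E\Big[\sum_{j<n}\alpha_j\ \Big|\ M_p\Big]\le k\lambda_0 .
\]
By Corollary \ref{cor:plog} and Markov's inequality, for a uniform $j<n$ we have $\alpha_j\le p^{-1/5}$ whp.

The hole is Boltzmann given its perimeter. By averaging, there is thus a deterministic $P$ with $|P-p|\le p^{0.9}$ such that $\alpha\le p^{-1/5}$ whp in the corresponding quad of $M_P$. By Lemma \ref{lem:fat}, each central edge $e$ then has length $w\le p^{-1/10}\plog$ in the rectangle. The harmonic measure of the top is at most $y/\lambda$, so $\Ex(e,J)\le w/\lambda$. By Corollary \ref{cor:plog} this is at most $p^{-1/11}$ whp. Since $J$ contains the far edges, $\pi_P\to0$.

\textsc{Step 2: $\pi_p\le\pi_P+o(1)$.}
In $M_p$, keep peeling the central edge of the far arc, counting new edges as far, until the perimeter equals $P$. In $p^{1.4}$ steps the perimeter fluctuates on the scale $p^{14/15}$, which is much larger than $p^{0.9}$ and much smaller than $p$. So whp it goes below $P$ and then above $P$ before the complement of the far arc is reached. Its upward steps have size $1$, so it hits $P$.

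The hole at that time is a copy of $M_P$. By the maximum principle, the harmonic measure of its far arc dominates that of the original far arc. So $\Ex(e,\text{far edges})$ has only increased.
\end{proof}

\subsection{Removing the logarithms}

\begin{proposition}\label{prop:moduli}
For every $\delta>0$, the extremal distances of $\delta$-quads in $M_p$ are tight.
\end{proposition}

\begin{proof}
Let $(M_p;I,J)$ be a $\delta$-quad, and run the rounds with the middle third $J^0$ of $J$ as target. Take $N$ and $\delta'$ from Lemma \ref{lem:rounds}. Decreasing $\delta'$ if necessary, choose arcs $J^0\subset J^1\subset\dots\subset J^{2N+1}\subset J$, each of which exceeds the previous one by at least $\delta'p$ edges at both ends. Outside an event of arbitrarily small probability:
\begin{itemize}
\item the conclusions of Lemmas \ref{lem:deg} and \ref{lem:rounds} hold;
\item the conclusion of Lemma \ref{lem:height} holds for all rounds and all $J^i$, with a large constant $\Lambda$;
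\item every $M^{(j)}$ has perimeter of order $p$, by \eqref{eq:perim}, and satisfies the conclusion of Proposition \ref{prop:edges} for edges at distance at least $\delta'p/3$.
\end{itemize}
The sources $I_j$ have at most $2N$ endpoints, so for some $i\le2N$ none of them lies in $J^{i+1}\setminus J^i$. Put $J^*=J^i$ and $\lambda_j=\lambda(M^{(j)};I_j,J^*)$. Until $J^*$ is reached, the four arcs of these quads have at least $\delta'p$ edges.

In their rectangles, all bottom and top edges have length at most $p^{-c}$. Indeed, a bottom edge $e$ of length $w$ is at distance at least $\delta'p/3$ from the top and from one side, say the right one. The harmonic measure of these two arcs dominates that of the right side in the half-infinite strip. Hence $Cp^{-1/11}\ge\int_e\tan(\pi x/2)\,dx\ge w^2/2$. Top edges are treated in the same way.

Suppose that $\lambda_j>\Lambda+2$. By Lemma \ref{lem:fat} the faces touching $J^*$ have diameter less than $1$, so round $j$ does not reach $J^*$. Let $y$ be the height in the rectangle of $M^{(j)}$, and view it as a function on the rectangle of $M^{(j+1)}$, with horizontal coordinate $x'$. It is harmonic, has zero normal derivative on the sides, has flux $1$, and equals $\lambda_j$ on the top. Its horizontal averages are therefore affine with slope $1$, which gives
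\[
\lambda_j-\lambda_{j+1}=\int_{I_{j+1}}y\,dx' .
\]
An edge of $I_{j+1}$ on which $y$ exceeds $\Lambda+1$ belongs to a face that the Brownian motion has visited and that has diameter at least $1$ in the old rectangle. Such faces lie below height $\plog$ and have area at least $1/\plog$, so there are at most $\plog$ of them. Their edges contribute at most $p^{-c}\plog$ to the integral. Hence $\lambda_j-\lambda_{j+1}\le\Lambda+2$ for large $p$.

Since $J^*$ is reached within $N$ rounds, $\lambda(M_p;I,J)\le\lambda_0\le N(\Lambda+2)$.
\end{proof}

\subsection{No large faces and no gaps}

\begin{proof}[Proof of Proposition \ref{prop:tight}]
We work in the coordinate $f_p$. For $\delta=1/10$, the set $J_e^\delta$ contains a third of the circle. By Proposition \ref{prop:edges}, whp all boundary edges thus have length $O(p^{-1/11})$. Apply Lemma \ref{lem:fat} after mapping $\D$ onto an equilateral triangle. We find that whp the faces touching the boundary have diameter $o(1)$, and that for fixed $\theta>0$ at most $\plog$ faces have diameter larger than $\theta$.

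Along a subsequence, and by Skorokhod's theorem, we may assume that almost surely $\psi_p(x)\to\psi(x)$ for all rational $x$, and that the face $t_p$ of largest diameter converges in the Hausdorff sense to a continuum $\Gamma$. By Proposition \ref{prop:moduli} no cross-ratio degenerates, so the monotone map $\psi$ is injective. We must show that $\Gamma$ is a point and that $\psi$ has no jump.

Both claims use the same experiment. Fix a position $a$ and arcs $J_0\subset J_0^+$ and $J_1$, all with rational coordinates in $\R/\mathbb Z$, such that $J_0$ lies in the interior of $J_0^+$ and $\{a\},J_0^+,J_1$ are disjoint. Explore along a reflected Brownian motion from $a$, with target $J_0^+$, until the path hits $J_1$. If the target has not been reached, the hole $M'$ is a Boltzmann triangulation with perimeter of order $p$. There are countably many such experiments. So if, on an event of positive probability, some experiment is suited to $(\psi,\Gamma)$, then a fixed one is suited with positive probability.

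\textsc{Faces.}
Suppose that $\Gamma$ contains two points $w_1\ne w_2$. Take two further points of the circle that are images of continuity points of $\psi$, and join them to $w_1$ and $w_2$, in a suitable order, by disjoint arcs in $\overline\D$. Let $\Omega_1\ni w_1$ and $\Omega_2\ni w_2$ be relatively open connected neighborhoods of these arcs, with disjoint closures. Choose $a$ and $J_1\not\ni w_1$ with images in $\Omega_1$, and $J_0^+\not\ni w_2$ with image in $\Omega_2$.

By Beurling's estimate, with conditional probability bounded below, the path stays in $\Omega_1$ and hits $t_p$ before it hits $J_1$. The target is then not reached, because faces touching the boundary are small, and $t_p$ is not a face of $M'$. For the same reason, the excursions of $\D$ from $J_0$ that hit $t_p$ before leaving $\Omega_2$ have mass bounded below. Each of them leaves $M'$ through an edge of a face that meets both $\Omega_1$ and $\Omega_2$. There are at most $\plog$ such edges, and they lie outside $J_0^+$. Proposition \ref{prop:edges}, applied to $M'$, bounds this mass by $p^{-1/11}\plog$ whp. This is a contradiction, so all faces are small.

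\textsc{Gaps.}
Suppose that $\psi$ jumps over an arc $G$ at $x$. Choose $J_1$ with $x$ in its interior. With conditional probability bounded below, the path stays close to the chord from $\psi(a)$ to the midpoint of $G$ until it hits $J_1$. Since faces are small, $M'$ then contains a fixed domain that joins $J_0$ to a sub-arc $G'$ of $G$. Hence $\Ex_{M'}(G',J_0)$ is bounded below. The edges of $G'$ lie within boundary distance $o(p)$ of an endpoint $v$ of the arc $\partial M'\cap\partial M_p$.

Now $v$ is determined by the exploration. By invariance under re-rooting, $(M',v)$ has the law of a Boltzmann triangulation with a uniform boundary vertex. In the disk uniformization, an arc of $o(p)$ edges around a uniform vertex has mean length $o(1)$. Its distance to the edges at boundary distance $cp$ is bounded below in probability, because the limits $\psi$ are injective. So $\Ex_{M'}(G',J_0)\to0$ in probability, which is again a contradiction.
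\end{proof}

\section{SLE$_6$ with restarts}\label{sec:restart}

\subsection{The exploration and its boundary lengths}

Mark a boundary edge $a$ of $M_p$, and take as target an independent uniform boundary vertex $b$. The hole will always have a marked edge. We write $L$ and $R$ for the numbers of boundary edges between this edge and $b$, on the left and on the right.

Fix $r\ge1$. The exploration is divided into \emph{stages}. A stage follows a new SLE$_6$ in the current hole, from the midpoint of the marked edge to $b$. Each step has two parts.
\begin{itemize}
\item The mark moves to the edge on which the curve hits the hole. This \emph{shift} changes $(L,R)$ by some $(\xi,-\xi)$. At the first step of a stage $\xi=0$.
\item The marked edge is peeled, and the mark goes to the new boundary edge. If there are two new edges, a fair coin decides. This changes $(L,R)$ by $(1,0)$, $(0,1)$, $(-k,0)$ or $(0,-k)$.
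\end{itemize}
Summing the two parts separately, we write
\[
(L_i,R_i)=(L_0,R_0)+(A_i,-A_i)+(S_i^-,S_i^+).
\]
A stage ends after the first step at which the increments since its beginning satisfy $|\Delta A|+|\Delta S^-|+|\Delta S^+|\ge r$. The piece cut off at that step, if any, is left unrevealed. In particular every piece of perimeter larger than $2r$ stays unrevealed. The exploration terminates as soon as $L\wedge R<r$.

From the beginning of a stage onwards, the number of edges of its right boundary that remain on the hole is the running minimum of $R$, and similarly on the left. During a stage, the newly exposed arc therefore has at most $4r+1$ edges. Shifts take place inside this arc, so $A$ varies by at most $5r$ in a stage.

Under $P_\infty$, where there is no termination, the stages are i.i.d. By reflection, their increments of $A$ are symmetric. Moreover $(S^-,S^+)$ is the random walk of Angel's percolation exploration. It converges after rescaling to two independent spectrally negative $\frac32$-stable processes \cite{Ang05}, \cite[Section 2.1]{Cur15}.

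\begin{lemma}\label{lem:stage}
There is $\theta>0$ such that, for large $r$, a stage lasts at least $\theta r^{3/2}$ steps with $P_\infty$-probability at least $1/2$.
\end{lemma}

\begin{proof}
Otherwise, along a sequence $r\to\infty$, the first stage ends within $o(r^{3/2})$ steps with probability at least $1/2$. During that time $S^\pm=o(r)$ with probability tending to $1$. By \eqref{eq:RN}, the same is true up to $o(1)$ in $M_{100r}$ with $b$ opposite to $a$.

On this event $|A|\ge r-o(r)$ at the end of the stage, so $L$ or $R$ has decreased by more than $r/2$. On that side, at least $r/2$ original boundary edges have been cut off, in steps of size $o(r)$. Each of them is thus within boundary distance $o(r)$ of a face visited by the curve. By Proposition \ref{prop:tight}, the SLE$_6$ comes within $o(1)$ of every point of a boundary arc whose length is bounded below in probability. Its trace is closed and contains no boundary arc, so this event has vanishing probability, a contradiction.
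\end{proof}

\begin{proposition}\label{prop:lengths}
Suppose that $r\to\infty$ and $r=o(p)$. For a constant $c_0$, the process $p^{-1}(L,R)_{\lfloor c_0p^{3/2}t\rfloor}$ converges in law, in the Skorokhod sense on compact subsets of $[0,\zeta)$, to the process of \textup{(Q)} with $x$ uniform. Jointly, the ranked perimeters of the pieces cut off, divided by $p$, converge to its ranked jumps.
\end{proposition}

\begin{proof}
Under $P_\infty$, by Lemma \ref{lem:stage}, the first $Tp^{3/2}$ steps whp contain $O((p/r)^{3/2})$ stages. By Kolmogorov's inequality, $\max|A|$ is at most of order $r(p/r)^{3/4}=o(p)$ in probability. So under $P_\infty$ the limit is a pair of independent stable processes.

Where $L\wedge R$ has stayed above $\delta p$, the density \eqref{eq:RN} is bounded and converges to $(L_t+R_t)^{-5/2}$. We thus obtain the density of (Q). These events exhaust $[0,\zeta)$ as $\delta\to0$, which gives the first claim. For the second claim, the perimeter tends to $0$ at $\zeta$, and by \eqref{eq:perim} a hole of small perimeter is unlikely to produce a large piece.
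\end{proof}

\subsection{The cost of a restart}

Let $G_0$ map $M_p$ onto $\HH$, sending the midpoint of $a$ to $0$, the middle of the right boundary to $1$, and $b$ to $\infty$. Let $M^{(k)}$ be the hole at the beginning of stage $k\ge0$, and $a_k$ the midpoint of its marked edge. Let $K_k$ be the hull $\HH\setminus G_0(M^{(k)})$. Define $G_k=g_{K_k}\circ G_0$, where $g_{K}:\HH\setminus K\to\HH$ has the hydrodynamic normalization.

We drive all the stages with a single process $W=\sqrt6B$ \emph{independent of $(M_p,a,b)$}, where $B$ is a standard Brownian motion. In the coordinate $G_k$, stage $k$ follows the Loewner chain driven by
\[
U_t=G_k(a_k)+W_t-W_{\sigma_k},\qquad\sigma_k\le t<\sigma_{k+1},
\]
where $\sigma_0=0$ and $\sigma_{k+1}$ is the time at which the stage ends. By the strong Markov property this is an SLE$_6$. Note that $2\sigma_k$ is at most the half-plane capacity of $K_k$.

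\begin{lemma}\label{lem:coord}
Fix $\delta>0$ and choose a stage $k$ by a stopping rule. On the event that $L\wedge R\ge\delta p$ up to its beginning, $\diam K_k$ and $\sigma_k$ are tight. So is the M\"obius map that takes the disk uniformization of $M^{(k)}$ to $G_k$.
\end{lemma}

\begin{proof}
Let $x_-<0<x_+<x_+'$ be the images under $G_0$ of the vertices at distance $\delta p/2$ from $b$ on the left, and at distances $\delta p/2$ and $\delta p/4$ from $b$ on the right. The map $g=g_{K_k}$ satisfies the standard inequalities
\[
g(x_+')-g(x_+)\le x_+'-x_+,\qquad g(x_+)-g(x_-)\ge\max(x_+-x_-,\,c\diam K_k).
\]
The quotient of the two left-hand sides is a cross-ratio, in $M^{(k)}$, of these three vertices and $b$. By \eqref{eq:perim} and Proposition \ref{prop:tight} it is bounded below in probability. So $K_k$ is bounded in probability, and the three images are bounded and separated.
\end{proof}

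Let $\hat g_k$ be the Loewner map at the end of stage $k$. Define the total error
\[
\mathrm{Err}=\sum_k\Big(\sup_{M^{(k+1)}}|G_{k+1}-\hat g_k\circ G_k|+|G_{k+1}(a_{k+1})-U_{\sigma_{k+1}-}|\Big),
\]
where the sum is over the stages that end before termination.

\begin{lemma}\label{lem:err}
One can choose $r=r_p\to\infty$ with $r_p=o(p)$ so that $\mathrm{Err}\to0$ in probability.
\end{lemma}

\begin{proof}
By a diagonal argument it suffices to treat $r=\eps p$ with $\eps$ fixed. The density \eqref{eq:RN} is then bounded before termination. Under $P_\infty$, termination would occur within $O(p^{3/2})$ steps in probability. By Lemma \ref{lem:stage} the number of stages is tight, so we may fix $k$.

Work in the coordinate $G_k$. By Lemma \ref{lem:coord} and Proposition \ref{prop:tight}, the region removed during stage $k$ is bounded in probability, and the faces visited have diameter $o(1)$. We use a standard consequence of Beurling's estimate \cite[Section 3.8]{Law05}. If a connected set of diameter $d$ in the Loewner domain touches its boundary, then its image under $\hat g_k$ has diameter $O(\sqrt d)$, uniformly when the set and the hull stay bounded.

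Let $\Omega\subset\HH$ be the image under $\hat g_k\circ G_k$ of the interior of $M^{(k+1)}$. Every newly exposed boundary point of $M^{(k+1)}$ lies on a visited face, and inside that face it is joined to the SLE hull or to $\R$. So every point of $\partial\Omega$ is joined to $\R$, outside $\Omega$, by a curve of diameter $o(1)$. Moving down vertically, the same holds for every point of $\HH\setminus\Omega$. Hence $\Omega\to\HH$ in the Carath\'eodory sense, and the complements of these domains are uniformly locally connected. These two properties imply uniform convergence of the Riemann maps up to the boundary \cite[Corollary 2.4]{Pom92}. So the normalized map $\HH\to\Omega$ tends to the identity uniformly, which handles the first term.

Finally, the interior of the last peeled face lies in the Loewner domain. Its image has diameter $o(1)$, and its closure contains both $U_{\sigma_{k+1}-}$ and the image of $a_{k+1}$. This handles the second term.
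\end{proof}

From now on $r=r_p$. Note that $|U-W|\le\mathrm{Err}$.

\subsection{The limit of one exploration}

Let $M^i$ be the piece cut off with the $i$th largest perimeter, rooted at the side of the face that cut it off. Let $f^i$ be its disk uniformization and $\psi^i$ its boundary parametrization. Put $F^i=G_0\circ(f^i)^{-1}:\D\to\HH$.

\begin{proposition}\label{prop:limit}
Consider jointly $W$, the rescaled process $(L,R)$, the boundary parametrization of $M_p$ in the coordinate $G_0$, and the pairs $(\psi^i,F^i)_{i\ge1}$, with local uniform convergence for $F^i$. This family is tight, and every subsequential limit has the following properties almost surely.
\begin{itemize}
\item[(i)] The SLE$_6$ $\gamma$ driven by $W$ carries $(L,R)$, and the labels on $\R$ are given by the limiting boundary parametrization.
\item[(ii)] $F^i$ maps $\D$ conformally onto the bubble of the $i$th largest jump. The map $F^i\circ\psi^i$ runs along its boundary from the closing point, at constant speed for the labels.
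\item[(iii)] If this bubble has an interval of $\R$ on its boundary, the convergence of $F^i$ extends by reflection across the corresponding open arc.
\end{itemize}
\end{proposition}

\begin{proof}
For rational $q\ge0$, consider the first stage that begins at or after step $c_0qp^{3/2}$. Write $G_q$ and $\sigma(q)$ for its coordinate and starting time. Let $X_q(\ell)$ be the image under $G_q$ of the right boundary point at distance $\ell p$ from $b$. Stages last $o(p^{3/2})$ steps, because the limit of $(L,R)$ is nowhere constant.

By Lemma \ref{lem:coord} and Propositions \ref{prop:tight} and \ref{prop:lengths}, we may pass to a subsequence and assume the following almost surely. We have $\mathrm{Err}\to0$, and $W$, $(L,R)$ and the $\psi^i$ converge. For rational $q<\zeta$, the time $\sigma(q)$ converges, and $X_q$ converges to a homeomorphism from $(0,R_q)$ onto $(W_{\sigma(q)},\infty)$. The left side is treated in the same way throughout.

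The image of a point under the successive maps $G_k$ follows Loewner's equation driven by $U$, up to jumps of total size at most $\mathrm{Err}$. Gronwall's lemma for the backward flow gives $G_0\circ G_q^{-1}\to g_{\sigma(q)}^{-1}$ locally uniformly in $\HH$.

\textsc{Property (a).}
Let $\ell<\ell'<\inf_{[q,q']}R$. For large $p$, the two corresponding points stay on the boundary of the hole between $q$ and $q'$. Their images therefore stay to the right of $U$. Loewner's flow decreases the distance between them. So the outer one remains at distance at least $X_{q'}(\ell)-X_{q'}(\ell')-o(1)$ from $U$, and its equation passes to the limit.

\textsc{The pieces.}
Let $s$ be the time of the $i$th largest jump, say a jump of $R$. Let $q<s$ be rational with $R_s<m:=\inf_{[q,s)}R$. Every compact arc with labels in $(R_s,m)$ eventually lies on the boundary of both $M^i$ and the hole at time $q$. On the corresponding arc of $\partial\D$, the maps $G_q\circ(f^i)^{-1}$ are real and converge to an injective function. After reflection they form a normal family of univalent maps. They therefore converge to a univalent map, in $\D$ and across the arc.

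It follows that $F^i$ converges, and the case $q=0$ gives (iii). The limit satisfies $F^i(\D)\subset H_{\sigma(q)}$. By Hurwitz's theorem, $F^i(\D)$ is disjoint from $H_{\sigma(q')}$ for every rational $q'>s$. As jump times are dense, $\sigma$ is strictly increasing.

\textsc{Property (b).}
For $\ell\in(R_s,m)$ as above, a neighborhood of $X_q(\ell)$ in $\HH$ is swallowed by time $\sigma(q')$. So the trajectory of $X_q(\ell)$ is dead by then, and so are all those closer to $W$. Almost surely, after time $q$, the process $R$ first passes below each rational level less than $R_q$ by a jump. This gives (b) for $\ell>\inf_{[q,q']}R$. The case of equality follows because survival is an open condition.

\textsc{Continuity of $\sigma$.}
Suppose that $\sigma$ jumps over an interval $(t,t')$ at $s$. The boundary created during $(t,t']$ has positive harmonic measure in $H_{t'}$. So there are two distinct trajectories on the same side, say the right, that are alive at time $t'$ but not at time $t$. Take a rational $q'>s$ such that both are alive at $\sigma(q')$, and let $\ell$ be the label of either one.

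By (b), $\ell<\inf_{[q,q']}R$ for all rational $q\in(s,q')$. By (a), $\ell\ge\inf_{[q,q']}R$ for all rational $q<s$, or for $q=0$ if $s=0$. Since $R$ has no upward jumps, $\ell=\inf_{[s,q']}R$. The two trajectories thus have the same label, which is absurd. Finally, $R\to0$ at $\zeta$, so by (b) every positive real is eventually swallowed and $\sigma(q)\to\infty$ as $q\uparrow\zeta$. This proves (i).

\textsc{Proof of (ii).}
Since $\sigma$ is continuous, the open set $F^i(\D)$ is swallowed exactly at time $\sigma(s)$. It is therefore contained in the bubble closed at that time. Letting $q\uparrow s$, we see that $F^i$ extends to $\partial\D\setminus\{1\}$, and maps it to the points of the trajectories with labels in $(R_s,R_{s-})$, as prescribed by $\psi^i$. Compose $F^i$ with a conformal map from the bubble onto $\D$, and reflect. We obtain a univalent meromorphic function on the sphere minus a point, hence a M\"obius map. So $F^i$ is onto the bubble.
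\end{proof}

\subsection{The lengths determine the topology}

\begin{lemma}\label{lem:match}
Suppose that two SLE$_6$ curves $\gamma$ and $\tilde\gamma$, coupled in any way, carry the same process $(L,R)$. Then there is a homeomorphism from $\gamma\cup\partial\HH$ onto $\tilde\gamma\cup\partial\HH$ that sends $\gamma(\sigma(s))$ to $\tilde\gamma(\tilde\sigma(s))$ for every $s$. It preserves the labels on $\R$ and on the boundary of every bubble.
\end{lemma}

\begin{proof}
By Definition \ref{def:carry}, the trajectories of the two flows are in bijection. The bijection preserves labels and order, and also birth and death times after the time change. Say that a trajectory is \emph{hit} if it dies strictly before all trajectories further out on the same side. In that case its point is $\gamma(t_2)$, where $t_2$ is its death time.

Conversely, suppose that $\gamma(t_2)\in\R\cup\gamma[0,u]$ for a rational $u<t_2$. Then the SLE$_6$ $g_u(\gamma(u+\cdot))$ is on the real line at time $t_2-u$, at a point that it has not visited before. The trajectory through this point is hit at time $t_2$. So $\gamma(t_2)$ is the real starting point of this trajectory, or equals $\gamma(t_1)$ with $t_1$ its birth time. There is no further coincidence, as $\gamma$ has no triple point and no real double point.

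Parametrize both sets by the compact space $[0,\zeta]\sqcup\partial\HH$, identifying the two copies of $\partial\HH$ through the labels. We have shown that the two parametrizations make the same identifications, so they induce a homeomorphism. It sends the point of each trajectory to the point of the corresponding trajectory.
\end{proof}

\section{Rigidity of space-filling SLE$_6$}\label{sec:rigid}

We recall some facts from \cite{She09,MS17}; see also \cite[Section 3]{GHS23}. A \emph{branching SLE$_6$} in $\D$ from $a$ is a family of SLE$_6$ curves aimed at all points, which agree until their targets are separated and then continue independently. Given the branch to a boundary point, its continuations in the bubbles are independent branching SLE$_6$ started from the closing points. The \emph{space-filling SLE$_6$} from $a$ to $b\in\partial\D$ is a continuous curve $\eta$ with the following properties. A \emph{segment} is a set $\eta[s,t]$ with $s<t$.

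\begin{itemize}
\item[(S1)] The branch to $z$ is obtained from $\eta$ by skipping the regions separated from $z$. Conversely, the order in which $\eta$ visits two given points is almost surely determined by the side on which the outer boundaries of their branches merge. Both rules commute with orientation-preserving homeomorphisms.
\item[(S2)] Segments have non-empty interiors, and these are disjoint for non-overlapping time intervals. The closure of each domain cut off by a branch is a segment.
\item[(S3)] For the whole-plane space-filling SLE$_6$, whose law is invariant under translations and dilations, the probability that some segment of diameter at least $1$ inside a given bounded set contains no ball of radius $x$ decays faster than every power of $x$ \cite[Proposition 3.4 and Remark 3.9]{GHM20}.
\item[(S4)] For a disk $V\Subset\D$, the law of the family of segments of $\eta$ contained in $V$ is absolutely continuous with respect to its whole-plane analog. Indeed, these segments are bounded by flow lines that merge inside $V$, so they are local functions of the underlying free field \cite{MS17}.
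\item[(S5)] Let $E$ be a polygon around $0$. As $r\to0$, the first point of $rE$ hit by a radial SLE$_6$ aimed at $0$, divided by $r$, converges in law to the harmonic measure of $E$ seen from infinity. This expresses that whole-plane SLE$_6$ has Brownian hitting distributions \cite[Section 6.6]{Law05}.
\end{itemize}

\begin{theorem}\label{thm:rigid}
Let $\eta,\tilde\eta$ be space-filling SLE$_6$ curves in $\D$, and let $\m,\tilde\m$ be random finite measures on $\D$ with full support. Suppose that $\m$ is independent of $\eta$ and that $\tilde\m$ is independent of $\tilde\eta$; the two pairs may be coupled in any way. Let $\phi$ be a random orientation-preserving homeomorphism of $\overline\D$ that sends $\m$ to $\tilde\m$, and $\eta$ to $\tilde\eta$ up to a time change. Then $\phi$ is almost surely a M\"obius map.
\end{theorem}

\subsection{Sums of squared diameters}

Given a finite set $\Pi\subset\D$, cut $\eta$ at its first visits to the points of $\Pi$. Call the resulting segments \emph{cells}, and let $\beta_C$ be a largest open ball contained in the cell $C$. By (S2) these balls are disjoint and avoid $\Pi$.

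\begin{lemma}\label{lem:squares}
For every disk $V\Subset\D$ there is $r_0>0$ such that the sum of $(\diam C)^4/|\beta_C|$, over the cells $C\subset V$ with $\diam C\le r_0$, is tight uniformly in the non-empty deterministic set $\Pi$.
\end{lemma}

\begin{proof}
Attach a cell of diameter in $(r,2r]$, with $r$ dyadic, to a dyadic square $Q$ of side $r$ that it meets. Then $C\subset5Q$. Choose $r_0$ so that all the squares $7Q$ involved lie in a fixed disk $V'\Subset\D$. Let $r\xi_Q$ be the infimum of the inradii of the segments of diameter more than $r$ that lie in the interior of $7Q$. At most $C\xi_Q^{-2}$ cells are attached to $Q$, and each contributes at most $Cr^2\xi_Q^{-2}$.

Let $d(z)$ be the distance from $z$ to $\Pi$, and put $\delta_Q=\max_{5Q}d/r$. A cell contains a point of $\Pi$ and its ball contains none. So if a cell is attached to $Q$, then $\xi_Q\le\delta_Q\le8$. The sum in the lemma is thus at most a constant times
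\[
Y=\sum_{Q:\,7Q\subset V'}r^2\xi_Q^{-4}\,\mathbf 1\{\xi_Q\le\delta_Q\le8\}.
\]
Under the whole-plane law, (S3) bounds the mean of the term indexed by $Q$ by $Cr^2\delta_Q^3\mathbf 1\{\delta_Q\le8\}$. When $\delta_Q\le8$, we have $\delta_Qr/2\le d\le12r$ on a ball of radius $\delta_Qr/2$ inside $13Q$. Therefore
\[
E[Y]\le C\sum_Q\int_{13Q}\frac dr\,\mathbf 1\{d\le12r\}\le C\int_{|z|\le2}\ \sum_{r\ \mathrm{dyadic}}\frac{d(z)}r\,\mathbf 1\{d(z)\le12r\}\,d^2z\le C .
\]
This bound does not depend on $\Pi$. Uniform tightness passes to the disk by (S4).
\end{proof}

\subsection{Isotropy at typical points}

Let $E,F$ be rectangles centered at $0$ whose boundaries meet in finitely many points. Let $\varpi(E,F)$ be the probability that Brownian motion from infinity hits $E$ before $F$. Put $r_k=1/k!$. Call a point $z$ \emph{typical} if, for every such pair, the indices $k$ for which the branch to $z$ hits $z+r_kE$ before $z+r_kF$ have density $\varpi(E,F)$.

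\begin{lemma}\label{lem:typical}
Almost surely, Lebesgue-almost every point is typical.
\end{lemma}

\begin{proof}
By Fubini's theorem we may fix $z$. Fix also $E$ and $F$, and let $\tau_k$ be the time at which the branch hits the circle of radius $\sqrt{r_{k-1}r_k}$ around $z$. For large $k$, the $k$th event is decided between $\tau_k$ and $\tau_{k+1}$. By Koebe's theorem, the uniformization of the domain remaining at time $\tau_k$ is close to a similarity at scale $r_k$. By (S5), the conditional probability of the event at time $\tau_k$ tends to $\varpi(E,F)$. The law of large numbers for martingales gives the density. The events are monotone in $E$ and $F$, and $\varpi$ is continuous, so a countable dense family of pairs suffices.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}

Given everything, sample i.i.d.\ points $z_1,z_2,\dots$ from the normalized measure $\m$. The sequence $(z_i)$ is independent of $\eta$, and the sequence $(\phi(z_i))$ is independent of $\tilde\eta$. The map $\phi$ sends the cells of $\{z_1,\dots,z_n\}$ to those of $\{\phi(z_1),\dots,\phi(z_n)\}$. Their diameters tend to $0$ uniformly, by (S2) and full support.

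Fix disks $V,\tilde V\Subset\D$. Put
\[
\rho_n=\sum_{C\subset V}\frac{(\diam C)^2}{|\beta_C|}\mathbf 1_{\beta_C},
\]
and define $\tilde\rho_n$ in the same way. By Lemma \ref{lem:squares}, almost surely $\rho_n$ and $\tilde\rho_n$ are bounded in $L^2$ along a common subsequence. We may thus assume that they converge weakly to functions $\rho,\tilde\rho\in L^2$.

Let $K$ be a compact subset of $O=V\cap\phi^{-1}(\tilde V)$, and let $K_y$ be its horizontal section at height $y$. The one-dimensional Hausdorff measure of $\phi(K_y)$ is at most $\liminf_n\sum_{C\cap K_y\ne\emptyset}\diam\phi(C)$. By Fatou's lemma and the Cauchy--Schwarz inequality,
\[
\int\mathcal H^1(\phi(K_y))\,dy\le\liminf_n\sum_{C\cap K\ne\emptyset}\diam C\,\diam\phi(C)\le\Big(\int_K\rho\Big)^{1/2}\Big(\int_{\phi(K)}\tilde\rho\Big)^{1/2}.
\]
The same holds for vertical sections. As $\phi$ is injective, the left-hand side is its variation along horizontal lines. So $\phi$ has bounded variation in $O$, and by inner regularity every Borel set $K\subset O$ satisfies
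\begin{equation}\label{eq:BV}
|D\phi|(K)\le2\Big(\int_K\rho\Big)^{1/2}\Big(\int_{\phi(K)}\tilde\rho\Big)^{1/2}.
\end{equation}
In particular $D\phi$ is absolutely continuous, that is, $\phi\in W^{1,1}(O)$. By the Gehring--Lehto theorem, $\phi$ is differentiable almost everywhere. On the set of differentiability we have $|\phi(K)|=\int_K\det D\phi$; see \cite[Section 3.3]{AIM09}.

The set where $\det D\phi=0$ has an image of measure zero. By \eqref{eq:BV}, $D\phi=0$ almost everywhere on it.

On the set where $\det D\phi>0$, preimages of null sets are null. By Lemma \ref{lem:typical}, for almost every $z$ in this set, $z$ is typical for $\eta$ and $\phi(z)$ is typical for $\tilde\eta$. By (S1), $\phi$ sends the branch to $z$ onto the branch to $\phi(z)$. Write $T=D\phi(z)$. For small $r$, the set $\phi(z+rE)-\phi(z)$ lies between $(1-\eps)rTE$ and $(1+\eps)rTE$. Hence
\[
\varpi(E,F)=\varpi(TE,TF)
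\]
for rectangles aligned with the singular directions of $T$. Let $E$ and $F$ shrink to two orthogonal segments of equal length. The left-hand side tends to $1/2$. Using the map $w\mapsto w^2$ and the arcsine law, the right-hand side tends to $\frac2\pi\arctan(s_1/s_2)$, where $s_1,s_2$ are the singular values of $T$. So $s_1=s_2$.

Thus $\bar\partial\phi=0$ almost everywhere, and $\phi$ is holomorphic in $O$ by Weyl's lemma. Letting $V$ and $\tilde V$ increase to $\D$ completes the proof. \qed

\section{The conformal measures}\label{sec:proof}

\subsection{Two nested explorations}

\paragraph{On the triangulation.}
Index pieces by finite words $u$ of positive integers. Explore $M^\emptyset=M_p$ as in Section \ref{sec:restart}, from an independent uniform edge to a uniform vertex. Let $M^{u1},M^{u2},\dots$ be the ranked pieces cut off from $M^u$. Explore each of them from its root edge to a uniform vertex, with a new Brownian motion. For a fixed word, whp the piece exists, has perimeter of order $p$, and is unrevealed before its own exploration starts.

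Take a subsequence along which the following converge jointly in law: $\psi_p$, the area measure $p^{-2}\sum_v\delta_{f_p(v)}$, the position of the starting edge, the volumes $|M^u|/p^2$, and the data of Proposition \ref{prop:limit} for every $u$. Call the first two limits $\psi$ and $\m$, and call $\A_u$ the limiting volumes.

Composing the limiting conformal maps, we obtain Jordan domains $B_u$ with $B_\emptyset=\D$, and curves $\gamma^u\subset\overline{B_u}$ whose bubbles are the $B_{ui}$. Each $\partial B_u$ has a length measure of full support and of total mass $\ell_u$, with $\ell_\emptyset=1$. The measures of a parent and of its child agree on common arcs. The construction gives three further properties.
\begin{itemize}
\item Condition on $\psi$, on $\m$, on the earlier generations and on the endpoints. Then the curves of a generation are independent SLE$_6$. For $u\ne\emptyset$, the curve $\gamma^u$ starts at the closing point of $B_u$. Each target is an independent uniform point for the length.
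\item The length processes $Y^u$ carried by the $\gamma^u$, rescaled to unit perimeter, are i.i.d.\ with the law in Proposition \ref{prop:lengths}.
\item In generation $k$ the variables $\A_u/\ell_u^2$ are i.i.d.\ with mean $2/3$, and are independent of $(Y^v)_{|v|<k}$.
\end{itemize}

\paragraph{On the quantum disk.}
Perform the same construction on the quantum disk of Theorem \ref{thm:disk}. Run an independent SLE$_6$ between two uniform boundary points. In each bubble, run an SLE$_6$ from the closing point to a uniform point, and continue. We put a tilde on these objects, and set $\tilde\A_u=\m_h(\tilde B_u)$. By (Q), the three properties above hold here too.

We couple the two constructions so that $Y^u=\tilde Y^u$ for all $u$, and so that the two starting points have the same length coordinate. In particular $\ell_u=\tilde\ell_u$.

\begin{lemma}\label{lem:shrink}
We have $\max_{|u|=k}\ell_u\to0$ and $\max_{|u|=k}\diam B_u\to0$ almost surely. Given $\m$ and the endpoints of $\gamma^\emptyset$, the curves $\gamma^u$ form a branching SLE$_6$. The same statements hold on the quantum disk.
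\end{lemma}

\begin{proof}
An independent SLE$_6$ has zero quantum area, so $\tilde\A_\emptyset=\sum_i\tilde\A_i$. Hence $\tilde\A_\emptyset^{5/4}>\sum_i\tilde\A_i^{5/4}$. Taking expectations, which are finite, gives $\theta:=E\sum_i\ell_i^{5/2}<1$. Then $E\sum_{|u|=k}\ell_u^{5/2}=\theta^k$, which proves the first claim.

Fill the bubbles of generation $k$ with independent branching SLE$_6$. By the Markov property and induction, the result is a branching SLE$_6$ for every $k$. So for fixed $z$, the curves that lead to the successive bubbles containing $z$ form a radial SLE$_6$ run up to some time $t_\infty$.

Suppose that $t_\infty<\infty$. For large $k$, the hull grown after generation $k$ is then small in the uniformization of the $k$th bubble. An arc of the boundary of that bubble thus lies on the boundary of all later ones. This arc has positive length, which contradicts the first claim. Hence $t_\infty=\infty$, and the $\gamma^u$ make up the whole branching SLE$_6$.

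In each generation only finitely many bubbles have diameter larger than $\delta$. If every generation had one, K\"onig's lemma would give a nested sequence of them. By (S2) their closures would contain a common segment, hence a ball around a rational point $z$. This contradicts $t_\infty=\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:disk}}

\textsc{The homeomorphism.}
Lemma \ref{lem:match} gives homeomorphisms $\gamma^u\cup\partial B_u\to\tilde\gamma^u\cup\partial\tilde B_u$. Those of a parent and of its child agree on the boundary of the child, because both preserve the length measured from the closing point. Combine the generations before $k$, and extend by arbitrary homeomorphisms to the bubbles of generation $k$. We obtain a homeomorphism $\phi_k$ of $\overline\D$. By Lemma \ref{lem:shrink}, $\phi_k$ and $\phi_k^{-1}$ converge uniformly. The limit $\phi$ is an orientation-preserving homeomorphism that sends each $\gamma^u$ to $\tilde\gamma^u$. On the circle, it sends $\psi(x)$ to the point at $\nu_h$-length $x$ from $1$. In particular it fixes the cube roots of unity.

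\textsc{The area.}
The measure $\m$ does not charge the curves. Indeed, $\gamma^u$ is conditionally independent of $\m$ and misses any given point other than its endpoints. Each endpoint is either sampled from a non-atomic law or lies on the parent curve.

Let $B_u^\circ$ be $\overline{B_u}$ minus the curves of the strict ancestors of $u$. This set is relatively open in $\overline\D$. By Proposition \ref{prop:limit} (ii) and (iii), each of its compact subsets is eventually covered by $f_p(M^u)$. Hence $\m(B_u^\circ)\le\A_u$. On the other hand,
\[
\sum_{|u|=k}\A_u\le\A_\emptyset=\m(\overline\D)=\sum_{|u|=k}\m(B^\circ_u).
\]
So $\m(B_u^\circ)=\A_u$, and $\A_u$ is the sum of the $\A_v$ over the descendants $v$ of $u$ in any generation $k$.

The weights $\ell_v^2$ have a sum of bounded mean and a maximum that tends to $0$. By the weak law of large numbers, $\A_u$ is the limit in probability of $\frac23\sum_v\ell_v^2$ as $k\to\infty$. The same formula holds for $\tilde\A_u$. Therefore $\phi_*\m$ and $\m_h$ agree on partitions whose mesh tends to $0$, and $\phi_*\m=\m_h$.

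\textsc{Conclusion.}
In particular $\m$ is carried by $\D$ and has full support. Let $\eta$ and $\tilde\eta$ be the space-filling curves of the two branching SLE$_6$, with the endpoints of $\gamma^\emptyset$ and $\tilde\gamma^\emptyset$. Apply (S1) to an i.i.d.\ sample from $\m$ and to its image, which are dense and independent of the respective curves. The two samples are visited in the same order, so $\phi$ sends $\eta$ to $\tilde\eta$.

After sending the endpoints to fixed positions by M\"obius maps, we may apply Theorem \ref{thm:rigid}. So $\phi$ is a M\"obius map. It fixes three points, hence it is the identity. Thus $\m=\m_h$, and the image of the Lebesgue measure under $\psi$ is $\nu_h$. All subsequential limits therefore have the stated law. The claim about faces is part of Proposition \ref{prop:tight}. \qed

\subsection{Proof of Theorem \ref{thm:half}}

Explore $M_p$, with target $v_{\lfloor p/2\rfloor}$, and $T_{\infty,\infty}$ along a reflected Brownian motion from the root edge. Stop when a boundary vertex at distance at least $\eps p$ from the root is reached. Under $P_\infty$ this happens no later than the first passage of the perimeter walk below $-2\eps p$. Up to that passage, the walk stays within $O(\eps p)$ of $0$ in probability. By \eqref{eq:RN}, the two revealed regions can thus be coupled to agree with a probability that tends to $1$ as $p\to\infty$ and then $\eps\to0$.

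Fix $\eps$. Reflected Brownian motion immediately separates a neighborhood of its starting point from the target. By Proposition \ref{prop:tight}, the image under $f_p$ of the revealed region therefore contains a neighborhood of $1$ in $\overline\D$ whose radius is bounded below in probability.

Now take $p=Kn$, and map $M_p$ onto $\HH$ by sending $v_0,v_n,v_{\lfloor p/2\rfloor}$ to $0,1,\infty$. In this coordinate the revealed region contains a half-disk centered at $0$, whose radius tends to infinity in probability as $n\to\infty$ and then $K\to\infty$. On the coupling event, consider the change of coordinates to $(f-\X_0)/(\X_n-\X_0)$. By reflection it is univalent and holomorphic on the whole disk, and it fixes $0$ and $1$. By Koebe's theorem it tends to the identity locally uniformly.

By Theorem \ref{thm:disk}, as $n\to\infty$, the counting measures of $M_{Kn}$ divided by $n$ and $n^2$ converge to the measures of a quantum disk of boundary length $K$. This disk is embedded in $\HH$ with its marked point at $0$, the opposite point at $\infty$, and $\nu_h[0,1]=1$. Near a length-typical boundary point, the quantum disk converges to the $\varrho$-quantum wedge \cite[Proposition 1.7]{She16}, \cite[Proposition 4.7]{DMS21}. So these measures converge to those of Theorem \ref{thm:half} as $K\to\infty$.

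Letting $n\to\infty$, then $K\to\infty$, then $\eps\to0$, we obtain the theorem in the coordinate $(f-\X_0)/(\X_n-\X_0)$. Since $\nu_h$ has full support, $(\X_1-\X_0)/(\X_n-\X_0)\to0$, that is, $\X_n\to\infty$. We may therefore use the coordinate $f/\X_n$ instead.

Finally, $\nu_h$ is locally a Gaussian multiplicative chaos on the line. It is non-atomic, has full support, and has dimension $1-\varrho^2/4=1/3$ \cite[Section 4]{RV14}. In particular it does not charge $0$ or $1$, so the restrictions to $[0,1]$ converge as well. \qed

\section{Discussion and comments}\label{sec:comments}

\paragraph{The assumption $(*)$.}
Proposition \ref{prop:lengths} gives, for the restarted curve, the conclusion that $(*)$ was designed to give for a single SLE$_6$. We have not estimated the accumulated shifts of a single SLE$_6$ beyond Lemma \ref{lem:stage}. The heuristic of \cite{Cur15} suggests that they are much smaller than $(*)$ requires.

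\begin{question}
For the SLE$_6$ exploration of the UIHPT without restarts, is $A_n/\sqrt n$ tight?
\end{question}

\paragraph{Distances and percolation.}
By Theorem \ref{thm:disk} and \cite{HS23}, the Riemann and Cardy embeddings of $M_p$ have the same limit in law. We have not shown that the two limits coincide when they are taken jointly. That would transfer the convergence of graph distances and of critical percolation to the Riemann uniformization.

\begin{question}
Is $f_p$ uniformly close to the Cardy embedding of $M_p$, transported to $\D$, with high probability?
\end{question}

\end{document}
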